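# The exterior Bernstein theorem without concavity holds exactly in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Liu proved that a solution with bounded Hessian of a uniformly elliptic equation $F(D^2u)=0$ in a planar exterior domain is asymptotically quadratic, without concavity of $F$. We show that this fails in every dimension $n\ge3$, even for smooth $F$. To do so we construct nonclassical solutions in $\mathbb R^3$; such solutions were previously known only for $n\ge5$. We also strengthen the planar theorem. A one-sided superquadratic bound on $u$ replaces the Hessian bound, $F$ needs to be regular at only one matrix, and for $F\in C^{1,1}$ we obtain the optimal remainder.

## 1. Introduction

An operator $F:\mathrm{Sym}(n)\to\mathbb R$ is *uniformly elliptic* if, for some $0<\lambda\le\Lambda$,
$$\lambda\operatorname{tr}N\le F(M+N)-F(M)\le\Lambda\operatorname{tr}N\qquad\text{for all }M\text{ and all }N\ge0 .$$
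Solutions of $F(D^2u)=0$ are continuous viscosity solutions.

### Previous results

Li and Liu [LL] treated exterior solutions in the plane with $F\in C^{1,1}$ and $D^2u$ bounded. They proved
$$u(x)=\tfrac12x^TAx+b\cdot x+d\log\varrho+c+\frac{e\cdot x}{\varrho^2}+\mathcal E(x),\qquad \varrho^2=x^Ta^{-1}x,\tag{1.1}$$
with $\mathcal E=O(|x|^{-2+\varepsilon})$ for every $\varepsilon>0$. Here $a=DF(A)$, which they normalize to the identity. Lian and Zhang [LZ] assumed only $|u|\le C|x|^2$, with no smoothness of $F$. They showed that $u$ is a quadratic polynomial plus a sublinear term controlled by Pucci's fundamental solution.

For $n\ge3$, the results of Li–Li–Yuan [LLY], Lian–Zhang [LZ] and Li–Liang [LLi] require a convexity-type condition on $F$. Some such condition is needed for $n\ge5$. Nadirashvili, Tkachev and Vlăduţ [NTV], following [NV1], found a nonquadratic $2$-homogeneous solution in $\mathbb R^5$. Solutions in $\mathbb R^5$ that are not $C^{1,1}$ appear in [NV3].

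There are no nonquadratic $2$-homogeneous solutions in $\mathbb R^3$ [HNY], and none in $\mathbb R^4$ that are analytic off the origin [NV4]. The recent examples of Chu [Ch1, Ch2] also have dimension at least five. To my knowledge, both the exterior Bernstein problem and interior $C^2$ regularity were open for $n=3,4$.

### New results

**Theorem A.** Let $3/2<\beta\le2$. There are a uniformly elliptic $F:\mathrm{Sym}(3)\to\mathbb R$, a number $\tau\in(0,1)$, and a solution $u\not\equiv0$ of $F(D^2u)=0$ in $\mathbb R^3$ such that $u\in C^\infty(\mathbb R^3\setminus\{0\})$ and
$$u(-\tau x_2,-\tau x_3,-\tau x_1)=-\tau^\beta u(x).\tag{1.2}$$

1. If $\beta=2$, then $F\in C^\infty$, with bounded derivatives of every positive order, and $D^2u\in L^\infty(\mathbb R^3)$. No polynomial $Q$ of degree at most two satisfies $u-Q=o(|x|^2)$, either as $x\to\infty$ or as $x\to0$.
2. If $\beta<2$, then near $0$ the function $u$ is in $C^{1,\beta-1}$ and in no better Hölder class. At infinity $D^2u\to0$, yet no such $Q$ satisfies $u-Q=o(|x|^\beta)$.

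**Theorem B.** Let $F:\mathrm{Sym}(2)\to\mathbb R$ be uniformly elliptic, and put $\alpha=2\lambda/(\lambda+\Lambda)$. Let $u$ solve $F(D^2u)=0$ outside a compact subset of $\mathbb R^2$. With $u^-=\max(-u,0)$, suppose that
$$\liminf_{R\to\infty}R^{-2-\alpha}\max_{|x|=R}u^-=0.\tag{1.3}$$

1. The Hessian $D^2u$ has a limit $A$ at infinity.
2. Suppose $F(A+N)=\operatorname{tr}(aN)+O(|N|^{1+\gamma})$ as $N\to0$, for some symmetric $a$ and some $\gamma\in(0,1]$. Then (1.1) holds with
$$\mathcal E=O(|x|^{-2\gamma})\ \text{ if }\gamma\notin\{\tfrac12,1\},\qquad \mathcal E=O(|x|^{-2\gamma}\log|x|)\ \text{ if }\gamma\in\{\tfrac12,1\}.$$
3. For $F\in C^{1,1}$, the remainder $O(|x|^{-2}\log|x|)$ cannot be improved.

**Corollary C.** Let $n\ge2$. Each of the following statements holds for all smooth uniformly elliptic $F$ on $\mathrm{Sym}(n)$ if and only if $n=2$.

- Every exterior solution with bounded Hessian equals a quadratic polynomial plus $o(|x|^2)$ at infinity.
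- Every solution in a ball is $C^2$.

The ellipticity ratio in Theorem A is not explicit. The exponent in (1.3) is sharp when $\lambda=\Lambda$, as harmonic cubics show. I do not claim that it is sharp otherwise.

### The idea of Theorem A

As in [NV1], it suffices to find $u$ whose Hessian differences are uniformly indefinite. A partial Legendre transform gives a compactly supported modification of
$$P(x)=\tfrac12(x_3-x_1x_2)^2$$
that has indefinite Hessian differences and an arbitrarily large second derivative in $x_3$ at the origin. Creating a large eigenvalue by a Legendre transform is an idea from the singular special Lagrangian examples of [NV2, WY].

Near the origin, our modification looks like a quadratic form plus a rescaled copy of $-P$ with the coordinates permuted. The modification can therefore be repeated, and the large second derivative compensates for the size lost in passing to a smaller scale. When $\beta=2$, the Hessian travels periodically around a hexagon formed by six edges of a cube of diagonal matrices.

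Sections 2–5 prove Theorem A. Section 6 proves Theorem B and the corollary.

## 2. Hyperbolic functions

Write $x=(x',x_3)\in\mathbb R^2\times\mathbb R$ and $E_i=e_i\otimes e_i$. For a symmetric matrix $M$, let $M[\xi]=\xi^TM\xi$, let $|M|$ be its operator norm, and let $M'$ be its upper left $2\times2$ block. We call $M$ *indefinite* if it has both a positive and a negative eigenvalue. A family of matrices is *uniformly indefinite* if, for some $c>0$, each member satisfies $\lambda_{\max}(M)\ge c|M|$ and $\lambda_{\min}(M)\le-c|M|$.

A function $f$, smooth near a set $K\subset\mathbb R^3$, is *hyperbolic on $K$* if

- **(H1)** $D^2f(X)-D^2f(Y)$ is indefinite for all distinct $X,Y\in K$;
- **(H2)** $D^2\partial_ef(X)$ is indefinite for all $X\in K$ and $e\ne0$.

Hyperbolicity is preserved by invertible linear changes of variables, multiplication by nonzero constants, and addition of quadratic polynomials.

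**Lemma 2.1.** Let $f$ be hyperbolic on a compact set $K$. Then its Hessian differences on $K$ are uniformly indefinite. If $K$ is also convex, then $f+\varphi$ is hyperbolic on $K$ whenever $\sup_K|D^3\varphi|$ is small enough. The last assertion also holds for $f=-x_1x_2x_3$ and $K=\mathbb R^3$.

*Proof.* Consider the matrices
$$\frac{D^2f(X)-D^2f(Y)}{|X-Y|}\quad(X\ne Y),\qquad D^2\partial_ef(X)\quad(|e|=1).$$
Together they form a compact set, since a limit of the first kind with $X-Y\to0$ is of the second kind. This set lies in the open set of indefinite matrices. For convex $K$, adding $\varphi$ changes each of these matrices by at most $C\sup_K|D^3\varphi|$. For $f=-x_1x_2x_3$ on $\mathbb R^3$, they are all traceless with Frobenius norm $\sqrt2$, so the same argument applies. ∎

**Lemma 2.2.** Let $W(x',p)$ be hyperbolic on $\mathbb R^3$, with $\sup W_{pp}<0$. Then
$$U(x)=\max_p\{px_3+W(x',p)\}$$
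is hyperbolic on $\mathbb R^3$. The maximizer $p=p(x)$ solves $x_3=-W_p(x',p)$, and
$$D^2U(x)[\xi]=D_{x'}^2W[\xi']+\frac{(\xi_3+D_{x'}W_p\cdot\xi')^2}{-W_{pp}}.\tag{2.1}$$

*Proof.* The map $x\mapsto(x',p(x))$ is a diffeomorphism of $\mathbb R^3$. Differentiating $DU=(D_{x'}W,p)$ gives (2.1). Equivalently,
$$D^2U[\xi]=\max_\pi\{2\pi\xi_3+D^2W[(\xi',\pi)]\},\qquad D^2W[(\xi',\pi)]=\min_{\xi_3}\{D^2U[\xi]-2\pi\xi_3\}.$$
By the second formula, $D^2U(X)\ge D^2U(Y)$ implies the same inequality for $D^2W$ at the corresponding points. This proves (H1).

Let $\pi(\xi)$ be the maximizer in the first formula. The linear map $\xi\mapsto(\xi',\pi(\xi))$ is invertible. Differentiate that formula in $x$. The terms containing the derivative of the maximizer vanish, so
$$D^2\partial_eU[\xi]=D^2\partial_{\tilde e}W[(\xi',\pi(\xi))],\qquad \tilde e=(e',\partial_ep)\neq0 .$$
This proves (H2). ∎

Taking $W=-px_1x_2-\frac12p^2$ shows that $P$ is hyperbolic on $\mathbb R^3$.

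We use the anisotropic scaling
$$\delta_tx=(tx',t^2x_3),\qquad \|x\|=\max(|x_1|,|x_2|,|x_3|^{1/2}),\qquad Q_\ell=\{\|x\|\le\ell\}.$$
Put $f^{(t)}=t^{-4}f\circ\delta_t$, and define $\langle M\rangle_t$ by $\langle M\rangle_t[\xi]=M[(\xi'/t,\xi_3)]$. Then
$$P^{(t)}=P,\qquad D^2f^{(t)}(x)=\langle D^2f(\delta_tx)\rangle_t .$$
The *weight* of a multi-index $\sigma$, or of the monomial $x^\sigma$, is $[\sigma]=\sigma_1+\sigma_2+2\sigma_3$.

**Lemma 2.3.** There is $c_0\in(0,1]$ such that, for every $x$ with $\|x\|=1$:

- **(P1)** $D^2P(x)[\xi]\ge3c_0$ for some unit vector $\xi\perp e_3$;
- **(P2)** $(D^2P(x)-\frac12E_3)[\xi]\le-3c_0$ for some unit vector $\xi$.

*Proof.* With $p=x_3-x_1x_2$, we have $(x',p)\ne0$ and
$$D^2P[\xi]=-2p\xi_1\xi_2+(\xi_3-l)^2,\qquad l=x_2\xi_1+x_1\xi_2 .$$
For $\xi_3=0$ this is $-2p\xi_1\xi_2+l^2$, which is positive for some $\xi'$. For $\xi_3=l$ we get $(D^2P-\frac12E_3)[\xi]=-2p\xi_1\xi_2-\frac12l^2$, which is negative for some $\xi'$. Compactness gives $c_0$. ∎

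## 3. The building block

The block depends on parameters $\kappa\in(0,\frac14]$ and $\mu\in(0,1)$. In Sections 3 and 4, constants denoted $C$ or $C_i$ are independent of $\kappa$, of $\mu$, and of the radius $r$ chosen below.

### 3.1. A modification of $P$

Fix a smooth, convex, nonincreasing $\chi_0:[0,\infty)\to[0,1]$ with $\chi_0(t)=1-t$ for $t\le\frac12$ and $\chi_0(t)=0$ for $t\ge2$. Set $\chi(x')=\chi_0(\kappa+|x'|^2)$. Its derivatives are bounded uniformly in $\kappa$, and
$$\min(\kappa+|x'|^2,\tfrac12)\le1-\chi\le\kappa+|x'|^2,\qquad |D\chi|\le2|x'|.\tag{3.1}$$
Choose $C_0\ge2$ with $|D^2\chi|\le C_0$, and put $\eta=1/(2C_0)\le\frac14$.

We need a function $g_0\in C_c^\infty((-1,1))$ such that
$$\begin{gathered}g_0(p)=\tfrac12p^2\ \text{ near }0,\qquad 0\le g_0\le\tfrac12p^2,\qquad -\eta\le g_0''\le1,\\ g_0(p)>0\ \text{ whenever }p\ne0\text{ and }g_0''(p)=1.\end{gathered}\tag{3.2}$$
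Take a smooth nonincreasing $\vartheta$ that equals $1$ on $(-\infty,0]$, equals $0$ on $[1,\infty)$, is concave on $(-\infty,\frac12]$, and has $\vartheta(\frac12)=\frac12$. Set $g_0(p)=\frac12p^2\vartheta(2+N^{-1}\log|p|)$. Then
$$g_0''=\vartheta+\frac{3\vartheta'}{2N}+\frac{\vartheta''}{2N^2},$$
and $\vartheta'=\vartheta''=0$ wherever $\vartheta=0$. So (3.2) holds for large $N$.

For $0<\varepsilon\le\eta$, the function $g(p)=\varepsilon^2g_0(p/\varepsilon)$ also satisfies (3.2), and it is supported in $(-\eta,\eta)$. Define
$$W(x',p)=-px_1x_2-\tfrac12p^2+\chi(x')g(p).$$
We have
$$\varepsilon^{-1}W(x',\varepsilon t)=-tx_1x_2-\tfrac\varepsilon2t^2+\varepsilon\chi(x')g_0(t).$$
By Lemma 2.1, we can fix $\varepsilon$ so that $W$ is hyperbolic on $\mathbb R^3$ for every $\kappa$. The function $a=-W_{pp}=1-\chi g''$ satisfies
$$\min(\kappa+|x'|^2,\tfrac12)\le a\le1+\eta.\tag{3.3}$$

Let $U$ be the transform of $W$ given by Lemma 2.2. Then
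$$x_3-x_1x_2=p-\chi(x')g'(p),\tag{3.4}$$
$$D^2U[\xi]=B[\xi']+\frac{(\xi_3+\nu\cdot\xi')^2}{a},\tag{3.5}$$
where
$$B=-pJ+g(p)D^2\chi,\qquad \nu=-Jx'+g'(p)D\chi,\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Since $|g'|\le\eta$, we have $|\nu|\le2|x'|$.

Near the origin we use the coordinates
$$z=z(x)=-\big(x_3/\kappa,\ x_1/\sqrt\kappa,\ x_2/\sqrt\kappa\big).$$

**Lemma 3.1.**

**(a)** $U$ is hyperbolic on $\mathbb R^3$, and $U=P$ outside $Q_{3/2}$.

**(b)** There are $r_0\in(0,\frac12)$ and a smooth function $R$ on $\mathbb R^3$, both independent of $\kappa$, such that
$$U(x)=\kappa\big(\tfrac12z_1^2+\tfrac12z_3^2-P(z)-R(z)\big)\qquad\text{for }\|z\|\le r_0 .\tag{3.6}$$
Moreover, $|\partial^\sigma R(z)|\le C\|z\|^{6-[\sigma]}$ for $z\in Q_1$ and $|\sigma|\le3$.

**(c)** If $1\le\ell\le\rho$ and $x\in Q_\ell$, then $M=\langle D^2U(x)\rangle_\rho$ satisfies
$$|M'|\le C_1(\ell/\rho)^2,\qquad M\ge(1-\eta)E_3-C_1(\ell/\rho)I.\tag{3.7}$$

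*Proof.* (a) Hyperbolicity follows from Lemma 2.2. If $(x',p(x))$ lies outside the support of $\chi g$, then $U(x)=P(x)$. Otherwise $|x'|^2\le2$ and $|p|\le\eta$. Then (3.4) gives $|x_3|\le1+2\eta$, so $x\in Q_{3/2}$.

(b) For small $\|z\|$ we have $1-\chi=\kappa(1+z_2^2+z_3^2)$, and $x_3-x_1x_2=-\kappa(z_1+z_2z_3)$. The number
$$p=-\frac{z_1+z_2z_3}{1+z_2^2+z_3^2}$$
lies in the interval where $g=\frac12p^2$, and it solves (3.4). Hence
$$\frac{U(x)}\kappa=\frac{(z_1+z_2z_3)^2}{2(1+z_2^2+z_3^2)}=\tfrac12z_1^2+z_1z_2z_3-\tfrac12z_1^2z_2^2-R(z).$$
The last equality defines a real analytic function $R$ on $\mathbb R^3$. All its Taylor monomials at $0$ have weight at least $6$, which gives the bounds on $R$. Finally,
$$z_1z_2z_3-\tfrac12z_1^2z_2^2=\tfrac12z_3^2-P(z).$$

(c) On $Q_\ell$, (3.3) and (3.4) give $|B|\le C\ell^2$, $|\nu|\le C\ell$, $|\nu|^2/a\le C\ell^2$ and $1/a\ge1-\eta$. Insert these bounds in
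$$M[\xi]=\rho^{-2}B[\xi']+a^{-1}(\xi_3+\rho^{-1}\nu\cdot\xi')^2.\qquad∎$$

### 3.2. Matching the outer and inner forms

Fix $\theta\in(0,1)$ with $C_1\theta\le c_0$. Then fix $L\ge2/\theta$ with $c_0L^2\ge1$. Let $\zeta$ be a smooth function that equals $0$ near $Q_L$ and $1$ outside $Q_{2L}$. The building block is
$$G=U+\varphi,\qquad \varphi=\zeta R^{(\mu)} .$$
Thus $G=U$ near $Q_L$, and $G=(P+R)^{(\mu)}$ outside $Q_{2L}$.

We have $\varphi^{(\rho)}=(\zeta\circ\delta_\rho)R^{(\mu\rho)}$. On $Q_1$, for $|\sigma|\le3$ and $\mu\rho\le1$,
$$|\partial^\sigma(\zeta\circ\delta_\rho)|\le C\|x\|^{-[\sigma]},\qquad |\partial^\sigma R^{(\mu\rho)}|\le C(\mu\rho)^2\|x\|^{6-[\sigma]} .$$
Since $[\sigma]\le6$, the product rule gives
$$\|\varphi^{(\rho)}\|_{C^3(Q_1)}\le C(\mu\rho)^2\qquad(0<\rho\le1/\mu).\tag{3.8}$$

Now fix $r\in(0,r_0)$, independent of $\kappa$ and $\mu$, so small that $30(C_1+1)r^2\le1$ and, for all $\rho\le r/\mu$,
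$$|D^2\varphi^{(\rho)}|\le c_0/2\ \text{ on }Q_1,\qquad P+\varphi^{(\rho)}\text{ is hyperbolic on }Q_1.\tag{3.9}$$
This is possible by (3.8) and Lemma 2.1. Put $\Omega=Q_{r/\mu}$.

**Lemma 3.2.** $G$ is hyperbolic on $\Omega$.

*Proof.* On $Q_L$ this is Lemma 3.1(a). It remains to consider $X,Y\in\Omega$ with $\rho=\|X\|>L$ and $\|Y\|\le\rho$.

Since $\theta\rho\ge2$, we have $G^{(\rho)}=P+\varphi^{(\rho)}$ near $\{\theta\le\|x\|\le1\}$. By (3.9), (H2) holds at $X$, and (H1) holds if $\|Y\|\ge\theta\rho$.

Suppose $\|Y\|\le\theta\rho$, and put $M=\langle D^2U(Y)\rangle_\rho$. Then
$$\langle D^2G(X)-D^2G(Y)\rangle_\rho=D^2P(\delta_{1/\rho}X)-M+Z,\qquad |Z|\le c_0 .$$
By (3.7) with $\ell=\theta\rho$, we have $|M'|\le c_0$ and $M\ge\frac12E_3-c_0I$. The displayed form is therefore at least $c_0$ on the vector in (P1), and at most $-c_0$ on the vector in (P2). ∎

The next lemma separates a block from the smaller blocks that will be inserted in it. Its constant is uniform as $\kappa\to0$, which will allow us to tie $\kappa$ to $\mu$.

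**Lemma 3.3.** Let $\Sigma=\operatorname{diag}(1,1,\sqrt\kappa)$. There are $c_1,\kappa_0>0$, independent of $\kappa$ and $\mu$, with the following property. If $\kappa\le\kappa_0$, $X\in\Omega$ and $\|z(X)\|\ge r$, then $H=\Sigma D^2G(X)\Sigma$ satisfies

- **(S1)** $(H-E_3-\eta E_2)[\xi]\ge c_1$ for some unit vector $\xi$;
- **(S2)** $(H-E_3)[\xi]\le-c_1$ for some unit vector $\xi\perp e_2$.

*Proof.* Suppose first that $\rho=\|X\|>L$. By (P1) and (3.9), $H[\xi]\ge2c_0\rho^2\ge2$ for some unit $\xi\perp e_3$. Also $H_{33}\le2\kappa\le\frac12$. So both claims hold with $c_1=\frac12$.

For $X\in Q_L$, (3.5) gives
$$H[\xi]=B[\xi']+(w\cdot\xi)^2,\qquad w=a^{-1/2}(\nu,\sqrt\kappa).$$
Here $p$, $B$ and $w$ do not depend on $\mu$, and they are bounded uniformly in $\kappa$.

If the lemma fails, there are $\kappa_j\to0$ and $X_j\in Q_L$ with $\|z(X_j)\|\ge r$ for which (S1) or (S2) fails with $c_1=1/j$. Pass to a subsequence along which $p_j,B_j,w_j,H_j$ converge to $p,B,w,H$. Then either

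(i) $H\le E_3+\eta E_2$, or

(ii) $H\ge E_3$ on $e_2^\perp$.

Put $t_j=|X_j'|^2/\kappa_j$, which is the value of $z_2^2+z_3^2$ at $X_j$. We show that in both cases $p=0$ and $t_j\to0$. This suffices: for large $j$, (3.4) then reads $-(z_1+z_2z_3)=p_j(1+t_j)$. Hence $z(X_j)\to0$, a contradiction.

*Case (i).* Test with $\xi=(1,-p/\eta,0)$. Since $g(p)=0$ for $|p|\ge\eta$, the contribution of $gD^2\chi$ to $B[\xi']$ has absolute value at most $C_0p^2$. Therefore
$$0\ge B[\xi']-\eta\xi_2^2\ge\frac{2p^2}\eta-C_0p^2-\frac{p^2}\eta=C_0p^2 .$$
So $p=0$ and $B=0$. For large $j$ we have $g''(p_j)=1$ and $g'(p_j)=p_j$. By (3.1), $a_j\le\kappa_j(1+t_j)$ and $|\nu_j|\ge(1-2|p_j|)|X_j'|$. Thus
$$|w_j'|^2\ge(1-2|p_j|)^2\frac{t_j}{1+t_j},\qquad w_{j,3}^2\ge\frac1{1+t_j}.$$
In particular $|w|\ge1$. Testing (i) with $\xi=w$ gives
$$|w|^2\le|w|^4\le w_3^2+\eta w_2^2 .$$
Since $\eta<1$, this forces $w'=0$, and so $t_j\to0$.

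*Case (ii).* Testing with $e_3$ gives $\lim\kappa_j/a_j\ge1$. Hence $a_j\to0$, and (3.3) gives $t_j\to0$. From $a_j=1-\chi g''(p_j)\to0$ we get $g''(p)=1$. Also $|w_j'|^2\le4t_j\to0$, and $D^2\chi(X_j')=-2I$ for large $j$. Testing with $e_1$ now gives $-2g(p)\ge0$. By the last property in (3.2), $p=0$. ∎

## 4. The self-similar function

### 4.1. Definition

Given $\beta\in(\frac32,2]$, choose $s\ge0$ with $\beta=\frac{8+3s}{4+2s}$. Set
$$\Theta=\mu^{-s},\qquad \kappa=\mu^4\Theta^{-3},\qquad \tau=\kappa\Theta=\mu^{4+2s}.$$
Then $\kappa\mu^4=\Theta\tau^2=\tau^\beta$. We take $\mu$ small. In particular, we require $\kappa\le\kappa_0$, $r/\mu>2L$, and $\Theta\ge2$ if $\beta<2$. If $\beta=2$, then $\Theta=1$.

Define the linear map
$$Tx=-\big(\sqrt\kappa\,\mu\,x_2,\ \sqrt\kappa\,\mu^2x_3,\ \kappa\mu\,x_1\big).$$
It satisfies $z(Tx)=\delta_\mu x$ and $T^3=-\tau^3I$. Thus $T\Omega=\{\|z\|\le r\}\subset Q_1$, and the cells
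$$\mathcal C_k=T^k(\Omega\setminus T\Omega),\qquad k\in\mathbb Z,$$
partition $\mathbb R^3\setminus\{0\}$.

Let $h=G$ on $\mathcal C_0$, and extend $h$ to $\mathbb R^3\setminus\{0\}$ by the rule
$$h(Tx)=\tfrac\kappa2(\mu^2x_1^2+\mu^4x_3^2)-\kappa\mu^4h(x).\tag{4.1}$$
If $2L<\|x\|<r_0/\mu$, then $G(x)=(P+R)^{(\mu)}(x)$ and $G(Tx)=U(Tx)$. By (3.6), $G$ itself satisfies (4.1) at such $x$. Consequently
$$h=G\quad\text{on the open set}\quad\{\|x\|<r_0/\mu\}\setminus TQ_{2L},\tag{4.2}$$
which contains $\overline{\mathcal C_0}$. Hence $h$ is smooth on $\mathbb R^3\setminus\{0\}$.

Let
$$\Gamma=\operatorname{diag}\big(\mu/\sqrt\Theta,\ \sqrt{\Theta\kappa},\ \sqrt\kappa\big),\qquad b=\frac{1-\kappa}{1+\Theta^3},$$
and let $(m_1,m_2,m_3)=(-\Theta^2b,\ \Theta b,\ -b-\kappa)$. Define
$$u(y)=h(\Gamma y)+\tfrac12\sum_im_iy_i^2,\qquad u(0)=0 .$$
Direct computation shows that $S=\Gamma^{-1}T\Gamma$ is the map $Sy=-\tau(y_2,y_3,y_1)$. The rule (4.1) becomes
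$$h(\Gamma Sy)=\tau^2\big(\tfrac12y_1^2+\tfrac12\Theta\kappa y_3^2-\Theta h(\Gamma y)\big).$$
The numbers $m_i$ satisfy
$$m_3+1=-\Theta m_1,\qquad m_1=-\Theta m_2,\qquad m_2+\Theta\kappa=-\Theta m_3 .$$
Therefore $u(Sy)=-\Theta\tau^2u(y)$, which is (1.2).

### 4.2. The Hessian differences

**Proposition 4.1.** For small $\mu$, the function $u$ satisfies (H2) on $\mathbb R^3\setminus\{0\}$. For distinct nonzero $y,\tilde y$, the matrix $D^2u(y)-D^2u(\tilde y)$ is indefinite, unless $\beta=2$ and $\tilde y=\tau^{6j}y$ for some $j\in\mathbb Z$. If $\beta<2$, these matrices are uniformly indefinite.

*Proof.* Property (H2) follows from (4.2), Lemma 3.2 and (4.1). For the differences, put
$$\mathcal D(x)=D^2u(\Gamma^{-1}x)=\Gamma D^2h(x)\Gamma+\operatorname{diag}(m_i),\qquad H(x)=\Sigma D^2h(x)\Sigma .$$
The differences of $\mathcal D$, of $H$ and of $D^2h$ between two points are congruent matrices. We may therefore use any of them to find a positive or a negative direction. By (1.2), with indices taken modulo $3$,
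$$\mathcal D_{ij}(Tx)=-\Theta\,\mathcal D_{i+1,j+1}(x).\tag{4.3}$$

It thus suffices to compare distinct points $X\in\mathcal C_0$ and $Y=T^kx$, where $x\in\mathcal C_0$ and $k\ge0$. If $\beta=2$, then $\mathcal D\circ T^6=\mathcal D$. In that case we may also assume $k\le3$, after exchanging the points if necessary. Note that (S1) and (S2) apply to $X$.

*Diagonal entries on $\mathcal C_0$.* By (3.7) and (3.9) with $\ell=\rho=r/\mu$, we have $|(D^2G)'|\le(C_1+1)r^2/\mu^2$ on $\Omega$. We also have $0\le\kappa G_{33}\le1$. This follows from (3.3) on $Q_L$ and from (3.9) outside $Q_L$. Since $\Theta^{-3}\le3b$, the choice of $r$ gives, for small $\mu$,
$$\mathcal D_{11}\le-0.9\,\Theta^2b,\qquad \mathcal D_{22}\ge0.9\,\Theta b,\qquad \max_i|\mathcal D_{ii}|\le1.1\,\Theta^3b\qquad\text{on }\mathcal C_0.\tag{4.4}$$
For $i=3$ we used $-b-\kappa\le\mathcal D_{33}\le1-b-\kappa=\Theta^3b$ and $\kappa\le3\mu^4b$.

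*A recursion for $H$.* Put $M(x)=\langle D^2h(x)\rangle_{1/\mu}$. Differentiating (4.1) twice in the direction $(\xi_3/\mu,\xi_1/\mu,\xi_2/\mu^2)$ gives
$$H(Tx)[\xi]=\xi_3^2+\xi_2^2-M(x)[(\xi_3,\xi_1,\xi_2)]\qquad(x\neq0).\tag{4.5}$$

*Case $k=0$, or $k=1$ with $x\notin Q_{2L}$.* Both points lie in $\Omega$, and $h=G$ near both by (4.2). Lemma 3.2 applies.

*Case $k=1$ with $x\in Q_{2L}$.* By (3.8), $|D^2\varphi|\le C\mu^2$ on $Q_{2L}$. Together with (3.7) for $\ell=2L$ and $\rho=1/\mu$, this gives
$$|M(x)'|\le C\mu^2,\qquad M(x)\ge(1-\eta)E_3-C\mu I .$$
By (4.5),
$$H(Y)\le E_3+\eta E_2+C\mu I,\qquad H(Y)\ge E_3-C\mu^2I\ \text{ on }e_2^\perp .$$
For small $\mu$, the form $H(Y)-H(X)$ is negative on the vector in (S1) and positive on the vector in (S2).

*Case $k=2$.* By (3.7) and (3.8) with $\ell=\rho=1/\mu$, we have $M(x)\ge-CI$. For $\xi\perp e_2$, two applications of (4.5) give
$$\begin{aligned}H(Y)[\xi]&=\xi_3^2-\mu^2H(Tx)[(\xi_3,\xi_1,0)]\\&=\xi_3^2-\mu^2\xi_1^2+\mu^2M(x)[(0,\xi_3,\xi_1)]\ \ge\ \xi_3^2-C\mu^2|\xi|^2 .\end{aligned}$$
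So $H(Y)-H(X)$ is positive on the vector in (S2). The direction $e_2$ is negative, since (4.3) and (4.4) give
$$\mathcal D_{22}(Y)=\Theta^2\mathcal D_{11}(x)<0<\mathcal D_{22}(X).$$

*Case $k=3$ with $\beta=2$.* Here $\mathcal D(Y)-\mathcal D(X)=-\mathcal D(x)-\mathcal D(X)$. By (4.4), its $11$ entry is positive and its $22$ entry is negative.

*Case $k\ge3$ with $\beta<2$.* By (4.3) and (4.4), $\mathcal D(Y)$ has two diagonal entries of opposite signs, each of absolute value at least $0.9\,\Theta^{k+1}b\ge1.8\,\Theta^kb$. The diagonal entries of $\mathcal D(X)$ have absolute value at most $1.1\,\Theta^kb$. So the difference has one diagonal entry at least $0.7\,\Theta^kb$ and another at most $-0.7\,\Theta^kb$. Its norm is at most $2\Theta^k\sup_{\mathcal C_0}|\mathcal D|$. These differences are therefore uniformly indefinite, over all $k\ge3$.

Finally, if $\beta<2$, we have shown that $h$ is hyperbolic on $\mathbb R^3\setminus\{0\}$. Lemma 2.1 on $\overline{\mathcal C_0\cup\mathcal C_1\cup\mathcal C_2}$ gives uniformity for $k\le2$. ∎

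## 5. The operator: proof of Theorem A

Fix $\mu$ as in Proposition 4.1, and let $\mathcal M=D^2u(\mathbb R^3\setminus\{0\})$. For $\Lambda\ge1$, put
$$\mathcal P(M)=\max\{\operatorname{tr}(AM):\Lambda^{-1}I\le A\le\Lambda I\}.$$
This function is subadditive. Any $F$ satisfying $F(M)-F(N)\le\mathcal P(M-N)$ for all $M,N$ is uniformly elliptic, with constants $\Lambda^{-1}$ and $\Lambda$.

If the differences of elements of $\mathcal M$ are uniformly indefinite, then for large $\Lambda$
$$\mathcal P(M-N)\ge|M-N|\qquad(M,N\in\mathcal M).\tag{5.1}$$

**The case $\beta<2$.** Proposition 4.1 gives (5.1). Use the standard extension
$$F(M)=\inf_{N\in\mathcal M}\mathcal P(M-N).$$
For any $N_0\in\mathcal M$, subadditivity and (5.1) give $F(M)\ge-\mathcal P(N_0-M)$. So $F$ is finite. It vanishes on $\mathcal M$ by (5.1), and it is uniformly elliptic by subadditivity.

**The case $\beta=2$.** By Proposition 4.1, $D^2u$ induces an injective immersion of the compact manifold $(\mathbb R^3\setminus\{0\})/(y\sim\tau^6y)$. Thus $\mathcal M$ is a compact embedded submanifold. Its normalized secants and unit tangent vectors form a compact set of indefinite matrices, so (5.1) holds. We construct a smooth $F$ in three steps.

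*A local operator.* For $N\in\mathcal M$, the tangent space $T_N\mathcal M$ is disjoint from the compact convex set $\{M\ge0:\operatorname{tr}M=1\}$. By separation, there is a positive definite $A(N)$ orthogonal to $T_N\mathcal M$. Projecting onto nearby normal spaces and using a partition of unity, we can choose $A(N)$ smoothly in $N$.

Let $\pi$ be the nearest-point projection onto $\mathcal M$ in the Frobenius norm, and let $\mathcal T_t$ be the closed $t$-neighbourhood of $\mathcal M$. Near $\mathcal M$, set
$$F_1(M)=\operatorname{tr}\big(A(\pi M)(M-\pi M)\big).$$
On $\mathcal M$ we have $F_1=0$ and $DF_1=A$. Choose $\delta>0$ and enlarge $\Lambda$ so that $F_1$ is smooth and $\Lambda^{-1}I\le DF_1\le\Lambda I$ on $\mathcal T_{3\delta}$.

*A global extension.* For small $t\in(0,\delta)$,
$$F_1(M)-F_1(N)\le\mathcal P(M-N)\qquad(M,N\in\mathcal T_t).$$
If $|M-N|\le\delta$, this follows by integrating along the segment. Otherwise the left side is at most $Ct$, and the right side is at least $\delta-Ct$ by (5.1). Hence
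$$F_0(M)=\min_{N\in\mathcal T_t}\{F_1(N)+\mathcal P(M-N)\}$$
is uniformly elliptic and equals $F_1$ on $\mathcal T_t$.

*Smoothing.* Take a smooth cutoff $0\le\psi\le1$, supported in the interior of $\mathcal T_t$ and equal to $1$ on $\mathcal M$. Let $\tilde F_0$ be a mollification of $F_0$, and put
$$F=\psi F_0+(1-\psi)\tilde F_0 .$$
Then $F$ is smooth, vanishes on $\mathcal M$, and has bounded derivatives of every positive order. Moreover,
$$DF=\psi DF_0+(1-\psi)D\tilde F_0+(F_0-\tilde F_0)D\psi .$$
The last term tends uniformly to $0$ with the mollification radius. So $F$ is uniformly elliptic when that radius is small.

**Conclusion.** In both cases $F(D^2u)=0$ classically away from $0$, and $u\not\equiv0$ by (H2). By (1.2), $|D^ju(y)|\le C_j|y|^{\beta-j}$. Hence $u\in C^{1,\beta-1}_{\rm loc}(\mathbb R^3)\cap W^{2,6}_{\rm loc}(\mathbb R^3)$.

A function in $W^{2,q}_{\rm loc}$, $q>n$, that satisfies a uniformly elliptic equation $F(D^2u)=0$ almost everywhere is a viscosity solution [Lio]. So $u$ is a solution on all of $\mathbb R^3$.

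Iterating (1.2) gives
$$u(-\tau^3y)=-\tau^{3\beta}u(y),\qquad u(\tau^6y)=\tau^{6\beta}u(y).\tag{5.2}$$

Suppose $\beta=2$ and $u-Q=o(|y|^2)$ at $0$ or at infinity. The second identity in (5.2) forces $u$ to equal the quadratic part of $Q$. Then $u$ is an even $2$-homogeneous function, and the first identity gives $u\equiv0$, a contradiction.

Suppose $\beta<2$. By (5.2), $u$ is not $o(|y|^\beta)$ at $0$ or at infinity. Since $u(0)=0$ and $Du(0)=0$, this excludes any better Hölder class at $0$. If $u-Q=o(|y|^\beta)$ at infinity, then $Q$ must be affine. Hence $u=o(|y|^\beta)$ there, again a contradiction. ∎

## 6. The plane: proof of Theorem B

Notation in this section is independent of Sections 2–5. We write $z=x_1+ix_2$. A map $f\in W^{1,2}_{\rm loc}$ is *$K$-quasiregular* if $|f_{\bar z}|\le\frac{K-1}{K+1}|f_z|$ almost everywhere.

We use the Krylov–Safonov Harnack inequality [CC, Theorem 4.3] and the following results.

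- **Nirenberg's estimate** ([Ni]; see [FR, Chapter 4] and [Ch1] for the viscosity form). Solutions in $B_1\subset\mathbb R^2$ are $C^2$. If $F(0)=0$, then $|D^2u(0)|\le C(\lambda,\Lambda)\sup_{B_1}|u|$.
- **Quasiregular maps** [AIM, Chapters 3 and 5]. A $K$-quasiregular map $f$ satisfies $\int\psi^2|Df|^2\le C(K)\int|D\psi|^2|f|^2$ for every cutoff $\psi$. It is the composition of a holomorphic function with a $K$-quasiconformal homeomorphism $\Phi$ of $\mathbb C$. Such a $\Phi$ satisfies $|\Phi(z)|\ge c|z|^{1/K}$ for large $|z|$.

The use of quasiregular maps follows [Ni, LL]. The barrier and Harnack argument in Step 1 is close to one in [LZ].

**Step 1: a two-sided bound along a sequence of circles.** After rescaling and subtracting a multiple of $|x|^2$, we may assume that $u$ is a solution near $\{|x|\ge1\}$ and that $F(0)=0$.

Whenever $F(M)=F(N)$, there is a matrix $\hat a$ with $\lambda I\le\hat a\le\Lambda I$ and $\operatorname{tr}(\hat a(M-N))=0$. In particular, $u$ solves a linear uniformly elliptic equation, for which the convex function $|x|$ is a subsolution.

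Let $m(R)=\min_{|x|=R}u$. If $R>2$ and $m(R)>m(1)$, comparison gives
$$u(x)\ge m(1)+\big(m(R)-m(1)\big)\frac{|x|-1}{R-1}\qquad(1\le|x|\le R).$$
Evaluating at $|x|=2$ shows that $m(R)\le CR$.

By (1.3) and the minimum principle, there are $R_j\to\infty$ such that $u\ge-o(R_j^{2+\alpha})$ on $\{1\le|x|\le R_j\}$. Since $m(R_j/2)\le CR_j$, the Harnack inequality gives $|u|=o(R_j^{2+\alpha})$ on $\{R_j/4\le|x|\le3R_j/4\}$. By Nirenberg's estimate,
$$\max_{|x|=R_j/2}|D^2u|=o(R_j^\alpha).\tag{6.1}$$

**Step 2: the limit of the Hessian.** Put $w=u_{zz}$ and $k=\frac{\Lambda-\lambda}{\Lambda+\lambda}$. The eigenvalues $n_1\ge n_2$ of $D^2u(x)-D^2u(y)$ satisfy $|n_1+n_2|\le k(n_1-n_2)$. Equivalently,
$$|u_{z\bar z}(x)-u_{z\bar z}(y)|\le k|w(x)-w(y)|.\tag{6.2}$$
Thus the difference quotients of $u_z$ are quasiregular with a fixed constant. They are also locally uniformly bounded. The integral estimate above gives $u\in W^{3,2}_{\rm loc}$.

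Passing to derivatives in (6.2), and using that $u_{z\bar z}$ is real, we obtain almost everywhere
$$2|w_{\bar z}|=|Du_{z\bar z}|\le k(|w_z|+|w_{\bar z}|).$$
So $w$ is $K$-quasiregular with $K=1/(1-k)=1/\alpha$.

Write $w=f\circ\Phi$, with $f$ holomorphic outside a compact set and $|\Phi(z)|\ge c|z|^\alpha$ for large $|z|$. By (6.1), $f(\zeta)/\zeta\to0$ uniformly along the nested Jordan curves $\Phi(\{|z|=R_j/2\})$. The maximum principle between these curves gives $f(\zeta)/\zeta\to0$ as $\zeta\to\infty$. Hence $f(\zeta)=f(\infty)+O(1/|\zeta|)$. With (6.2), this yields
$$D^2u=A+O(|x|^{-\alpha})$$
for some $A$, which proves part 1.

**Step 3: the Poisson equation.** Let $f$ be continuous on $\{|x|\ge1\}$ with $|f|\le C|x|^{-2-t}$, where $-2<t\le2$. We claim that $\Delta\psi=f$ has a distributional solution with $\psi=O(|x|^{-t})$ if $t\notin\mathbb Z$, and with $\psi=O(|x|^{-t}\log|x|)$ if $t\in\{1,2\}$.

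Let $f_m(r)$ be the angular Fourier coefficients of $f$. With $j=|m|\ge1$, set
$$\psi_m=\frac1{2j}\Big(r^j\!\int^r\!s^{1-j}f_m\,ds-r^{-j}\!\int^r\!s^{1+j}f_m\,ds\Big),\qquad \psi_0=\int^r\frac1s\int^s\!\sigma f_0\,d\sigma\,ds .$$
Each integral starts at $\infty$ if the power bounding its integrand is integrable there, and at $1$ otherwise. Each mode solves its ordinary differential equation and obeys the claimed bound. For $j\ge3$ we have $|\psi_m|\le Cj^{-2}r^{-t}$. Summing the modes proves the claim.

**Step 4: the expansion.** Ellipticity makes $a$ positive definite, so after a linear change of variables $a=I$. Let $\phi=u-\frac12x^TAx$. Then $\phi=o(|x|^2)$, $F(A+D^2\phi)=0=F(A)$, and near infinity
$$|\Delta\phi|\le C|D^2\phi|^{1+\gamma}.$$

Suppose $D^2\phi=O(|x|^{-s})$ with $0<s<2$. By Step 2 this holds for $s=\alpha$. Choose a noninteger $s'\in(s(1+\frac\gamma2),s(1+\gamma)]$. Step 3 gives $\psi=O(|x|^{2-s'})$ with $\Delta\psi=\Delta\phi$ near infinity. The harmonic function $\phi-\psi$ is $o(|x|^2)$, so
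$$\phi-\psi=b\cdot x+d\log|x|+c+\frac{e\cdot x}{|x|^2}+O(|x|^{-2}).\tag{6.3}$$

Apply Nirenberg's estimate to $\phi-b\cdot x-d\log|x_0|$ on $B_{|x_0|/2}(x_0)$. It gives $D^2\phi=O(|x|^{-\min(s',2)})$. After finitely many repetitions we reach $D^2\phi=O(|x|^{-2})$.

Then $\Delta\phi=O(|x|^{-2-2\gamma})$. Step 3 with $t=2\gamma$, followed by (6.3), proves part 2.

**Step 5: optimality.** In polar coordinates, let
$$u=\log r+r^{-2}\log r\,\cos2\theta .$$
With $\zeta=z^{-2}$, direct computation gives
$$\Delta u=-4|\zeta|\operatorname{Re}\zeta,\qquad w=u_{zz}=-\tfrac12\zeta(1+\operatorname{Re}\zeta)-\zeta^2-\tfrac32\zeta^2\log|\zeta| .$$
The map $\zeta\mapsto w$ is a $C^1$ diffeomorphism near $0$, smooth away from $0$. It and its inverse have second derivatives of size $O(|\log|\zeta||)$. The function $|\zeta|\operatorname{Re}\zeta$ has bounded second derivatives and gradient $O(|\zeta|)$.

By the chain rule, $\Delta u=q(w)$, where $q$ is $C^{1,1}$ near $0$, $q(0)=0$ and $Dq(0)=0$. Cutting $q$ off at a small scale gives $\tilde q\in C^{1,1}(\mathbb C)$ that agrees with $q$ near $0$ and has arbitrarily small Lipschitz constant. The operator
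$$F(M)=\operatorname{tr}M-\tilde q\big(\tfrac14(M_{11}-M_{22}-2iM_{12})\big)$$
is then uniformly elliptic and $C^{1,1}$, and $F(D^2u)=0$ for large $|x|$. The remainder in (1.1) is exactly $r^{-2}\log r\cos2\theta$. This proves part 3. ∎

**Proof of Corollary C.** For $n=2$, use Theorem B and Nirenberg's theorem. For $n=3$, use Theorem A with $\beta=2$.

For $n>3$, regard the same $u$ as independent of $x_4,\dots,x_n$, and take
$$F_n(M)=F\big((M_{ij})_{i,j\le3}\big)+\sum_{i>3}M_{ii}.$$
This operator is smooth and uniformly elliptic. Restricting test functions to three-dimensional slices and to the remaining coordinate lines shows that $u$ is a viscosity solution. Its Hessian is bounded, and both statements fail by restriction to $\mathbb R^3$. ∎
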